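\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\fL}{f_{\mathsf L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cone}{cone}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Submodular Maximization by Randomized Pivoting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bruggmann and Zenklusen showed that local search along the edges of a $0/1$-polytope approximates monotone submodular maximization within $1/2$, and non-monotone submodular maximization over a down-closed family within $1/4$. We raise the second factor to $2/5$. More generally, we obtain the factor $1/(\alpha+3/2)$ for every $\alpha$-conic neighborhood. This gives polynomial-time $(2/5-\eps)$-approximations for matchings and for the intersection of two matroids.

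We also treat families that are not down-closed. From a random start that contains each element with probability at most $m$, at most $n$ pivots give a $(1-m)/4$-approximation, and this factor is optimal.

Finally, we prove lower bounds for all algorithms that access the constraint through its neighborhoods. The monotone factor $1/(\alpha+1)$ of Bruggmann and Zenklusen is optimal for every $\alpha\ge1$. For non-monotone functions and polyhedral neighborhoods, the factor $\sqrt3/4\approx0.433$ cannot be exceeded.
\end{abstract}

\section{Introduction}

Let $E$ be a set of $n$ elements, let $\F\subseteq2^E$ be a non-empty family of feasible sets, and let $f\colon2^E\to\mathbb R_{\ge0}$ be submodular, that is, $f(S\cup T)+f(S\cap T)\le f(S)+f(T)$ for all $S,T\subseteq E$. We study the problem
\[
\max_{F\in\F}f(F)\enspace,\tag{$\mathsf{CSFM}$}
\]
and write $\OPT$ for an optimal solution. We ask how well this problem can be approximated by an algorithm that, like the simplex method, moves from a feasible set to one of its neighbors. Such a move is a \emph{pivot}.

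We use the framework of Bruggmann and Zenklusen~\cite{BZ}. Let $\chi^S$ be the characteristic vector of $S$, and let $P_\F$ be the convex hull of $\{\chi^F\mid F\in\F\}$. For $\alpha\ge1$, put
\[
d_\alpha(S,T):=\chi^{T\setminus S}-\alpha\chi^{S\setminus T}\enspace.
\]
A \emph{neighborhood function} $N$ assigns to each $S\in\F$ a family $N(S)\subseteq\F$ containing $S$. It is \emph{$\alpha$-conic} if
\[
d_\alpha(S,T)\in\cone\{\chi^A-\chi^S\mid A\in N(S)\}\qquad\forall S,T\in\F\enspace.
\]
This is the definition in~\cite{BZ} after shifting and scaling. The \emph{polyhedral} neighborhood $N_\F(S)$ consists of $S$ and the sets adjacent to it in $P_\F$. It is always $1$-conic.

Algorithms access $f$ through a value oracle. They access $\F$ through a \emph{neighborhood oracle}, which, given $S\subseteq E$, either lists $N(S)$ or reports that $S\notin\F$. An algorithm is \emph{efficient} if its running time is polynomial in $n$ and in the lengths of the lists it receives. Arithmetic operations have unit cost.

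\subsection{Background}

The main theorem of~\cite{BZ} implies that a local optimum $S$ for an $\alpha$-conic neighborhood satisfies
\begin{equation}\label{eq:localopt}
(\alpha+1)f(S)\ge f(S\cup\OPT)+\alpha f(S\cap\OPT)\enspace.
\end{equation}
For monotone $f$, this yields the factor $1/(\alpha+1)$. For non-monotone $f$ and down-closed $\F$, Bruggmann and Zenklusen repeat the search on shrinking ground sets, following~\cite{LMNS}, and obtain
\[
\frac{\lfloor\alpha\rfloor}{(\lfloor\alpha\rfloor+1)(\alpha+1)}-\eps\enspace.
\]
This is $1/4-\eps$ for polyhedral neighborhoods. It also recovers the factor $1/(k+1+\frac1{k-1}+\eps)$ for the intersection of $k$ matroids~\cite{LSV} and for $k$-exchange systems~\cite{FNSW,Fthesis}. To our knowledge, $1/4-\eps$ is still the best published guarantee for non-monotone maximization over matchings or over two matroids.

There has been recent progress at both ends of the range of $k$. For one matroid, the factor $0.401$ of Buchbinder and Feldman~\cite{BF} was improved to $4/9$ by Aggarwal and Lu~\cite{AL}, and to $2\sqrt3-3\approx0.464$ by Aggarwal and Du~\cite{AD}. These algorithms round a fractional solution without loss, which is not possible for general polytopes. For many matroids, Feldman and Ward~\cite{FW} obtained the factor $1/(0.819k+O(k^{2/3}))$, and Singer and Thiery~\cite{ST} obtained $1/(k/2+o(k))$ for monotone functions.

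Without down-closedness, no constant factor is possible in general~\cite{V}. For the continuous problem over a convex set $P$, the optimal factor is $(1-m)/4$, where $m=\min_{x\in P}\|x\|_\infty$. The algorithm is due to Du~\cite{Du} and the lower bound to Mualem and Feldman~\cite{MF}.

\subsection{Main results and techniques}

Our main result improves the non-monotone guarantee of~\cite{BZ} for every $\alpha$.

\begin{thm}\label{thm:main}
Let $\F$ be down-closed, let $N$ be $\alpha$-conic, and let $\eps>0$. There is an efficient randomized algorithm that makes $n\cdot\operatorname{poly}(\alpha,1/\eps)$ pivots and returns a set $D\in\F$ with
\[
\E[f(D)]\ge\frac{1-\eps}{\alpha+3/2}\,f(\OPT)\enspace.
\]
In particular, polyhedral neighborhoods give a $(2/5-\eps)$-approximation.
\end{thm}

\begin{cor}\label{cor:k}
For fixed $k\ge2$ and $\eps>0$, there is a randomized polynomial-time $1/(k+\frac12+\eps)$-approximation for non-negative submodular maximization over the intersection of $k$ matroids and over $k$-exchange systems.
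\end{cor}

The right-hand side of~\eqref{eq:localopt} is small when $S$ contains elements that destroy the value of $\OPT$. We therefore give each element of $S$ a level $y(e)\in[0,1]$ and pivot with respect to a potential that involves the Lov\'asz extension of $f$ at $y$. Levels decay over time, and elements that have been used often enter at a low level. This limits the damage any element can do. It also hides the value of useful elements, which we recover by running the double greedy algorithm between each level set of $y$ and $S$.

Several ingredients have precedents. Guiding local search by a potential is the non-oblivious approach, used for submodular functions by Filmus and Ward~\cite{FiW}. Random moves keep marginals small in the random greedy algorithm~\cite{BFNS14}, and random swap processes for one matroid are studied in~\cite{GKSS,KOSS}. Unconstrained maximization inside a feasible set goes back to Gupta et al.~\cite{GRST}, and the refined form of the double greedy guarantee is also central to~\cite{BF}. Our entry levels are adjusted in the manner of online gradient descent~\cite{Z}.

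A simpler version of the same pivot rule needs no down-closedness. It gives an integral counterpart of the results in~\cite{Du,MF}.

\begin{thm}\label{thm:general}
Let $0\le m<1$, let $\F$ be arbitrary, and let $N=N_\F$. Suppose we are given a random set $S_0\in\F$ with $\Pr[e\in S_0]\le m$ for all $e\in E$.
\begin{enumerate}
\item[(i)] An efficient randomized algorithm makes at most $n$ pivots and achieves the factor $(1-m)/4$ in expectation.
\item[(ii)] For every $\eps>0$, the factor $(1-m)/4+\eps$ requires exponentially many value queries, even for an explicit family in which neighbors differ in two elements.
\end{enumerate}
\end{thm}

So the factor $1/4$ of~\cite{BZ} holds whenever $\emptyset\in\F$, and it is optimal under this hypothesis. Our last result limits what neighborhoods can achieve for down-closed families.

\begin{thm}\label{thm:hard}
Fix $\alpha\ge1$ and $\eps>0$. There is $c>0$ such that for infinitely many $n$ there are random instances, with $\F$ down-closed and $N$ $\alpha$-conic, with the following property. With probability at least $1-2^{-cn}$, an algorithm making at most $2^{cn}$ oracle calls sees only neighborhoods of polynomial size and returns a set of value at most $(\rho^*+\eps)f(\OPT)$, where
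\begin{enumerate}
\item[(i)] $\rho^*=1/(\alpha+1)$, and $f$ is a fixed monotone function; or
\item[(ii)] $\rho^*=\sqrt{\alpha(\alpha+2)}/(\alpha+1)^2$, and $f$ is non-monotone.
\end{enumerate}
For $\alpha=1$, the function $N$ is the polyhedral neighborhood function.
\end{thm}

Part~(i) shows that the monotone guarantee of~\cite{BZ} is optimal in this model. By part~(ii), the best factor for down-closed families with polyhedral neighborhoods lies between $2/5$ and $\sqrt3/4$. In particular, neither $4/9$ nor $2\sqrt3-3$ extends from matroids to this setting. We do not close the remaining gap.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the known results that our algorithms use. Section~\ref{sec:ls} proves Theorem~\ref{thm:general}(i), Theorem~\ref{thm:main}, and Corollary~\ref{cor:k}. Section~\ref{sec:hard} contains the lower bounds.

\section{Preliminaries}\label{sec:prelim}

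We write $x_+=\max\{x,0\}$, and $\circ$ for the coordinate-wise product. The Lov\'asz extension of $f$ is
\[
\fL(x):=\int_0^1f(\{e\mid x(e)\ge t\})\,dt\enspace,\qquad x\in[0,1]^E\enspace.
\]
For submodular $f$ it is convex. We use this through the following lemma, whose argument also appears in~\cite{BZ}.

\begin{lem}\label{lem:sep}
Let $w_B\ge0$ for $B\subseteq E$, let $W=\sum_Bw_B>0$, and let $x=\sum_Bw_B\chi^B$. Suppose that $x\ge a$ on $T$ and $x\le b$ on $E\setminus T$, where $0\le b\le a\le W$. Then $\sum_Bw_Bf(B)\ge(a-b)f(T)$.
\end{lem}
\begin{proof}
By convexity, the sum is at least $W\fL(x/W)$. For $t\in(b/W,a/W]$ the level set of $x/W$ is $T$, and all other level sets have non-negative value.
\end{proof}

The next statement is the inequality from which Buchbinder, Feldman, Naor, and Schwartz~\cite{BFNS15} deduce their factor $1/2$, applied to the sets between $X$ and $Y$.

\begin{lem}[\cite{BFNS15}]\label{lem:dg}
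Given $X\subseteq Y\subseteq E$, the randomized double greedy algorithm returns in linear time a set $\mathsf{DG}(X,Y)$ between $X$ and $Y$ such that, for every $B$ with $X\subseteq B\subseteq Y$,
\[
\E[f(\mathsf{DG}(X,Y))]\ge\tfrac14f(X)+\tfrac14f(Y)+\tfrac12f(B)\enspace.
\]
\end{lem}

Finally, we need the cone inequality behind~\eqref{eq:localopt}.

\begin{thm}[{\cite[Theorem~4]{BZ}}]\label{thm:BZ}
Let $N$ be $\alpha$-conic, let $g\colon2^E\to\mathbb R_{\ge0}$ be submodular, and let $S,T\in\F$. There are $\lambda_A\ge0$ for $A\in N(S)$ with $\sum_A\lambda_A(\chi^A-\chi^S)=d_\alpha(S,T)$ and
\begin{equation}\label{eq:cone}
\sum_A\lambda_A\big(g(A)-g(S)\big)\ge g(S\cup T)+\alpha g(S\cap T)-(\alpha+1)g(S)\enspace.
\end{equation}
\end{thm}

\section{Randomized local search}\label{sec:ls}

\subsection{Pivots with bounded rates}

For $S\in\F$ and a non-negative submodular function $g$, let $\mathsf{LP}(g,S)$ be the following linear program, with one variable $\lambda_A\ge0$ for each $A\in N(S)\setminus\{S\}$:
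\[
\max\ \sum_A\lambda_A\big(g(A)-g(S)\big)\quad\text{s.t.}\quad
\sum_{A\ni e}\lambda_A\le1\ \ (e\notin S),\qquad
\sum_{A\not\ni e}\lambda_A\le\alpha\ \ (e\in S)\enspace.
\]
Every variable occurs in some constraint, so $\sum_A\lambda_A\le\alpha n$. The coefficients in Theorem~\ref{thm:BZ} are feasible. Hence an optimal solution satisfies~\eqref{eq:cone} for every $T\in\F$.

Our algorithms pivot to $A$ with probability $\delta\lambda_A$, for a small $\delta$. In one step, an absent element then enters with probability at most $\delta$, and a present element leaves with probability at most $\alpha\delta$.

\begin{proof}[Proof of Theorem~\ref{thm:general}(i)]
Here $\alpha=1$. Let $\delta=1-2^{-1/n}\le\min\{1/2,1/n\}$. For $i=0,\dots,n-1$, solve $\mathsf{LP}(f,S_i)$ and set $S_{i+1}=A$ with probability $\delta\lambda_A$. With the remaining probability set $S_{i+1}=S_i$. Return $S_n$.

Every element is absent from $S_i$ with probability at least $(1-m)(1-\delta)^i$. Lemma~\ref{lem:sep} gives $\E[f(S_i\cup\OPT)]\ge(1-m)(1-\delta)^if(\OPT)$. By~\eqref{eq:cone},
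\[
\E[f(S_{i+1})]\ge(1-2\delta)\E[f(S_i)]+\delta(1-m)(1-\delta)^if(\OPT)\enspace.
\]
By induction, $\E[f(S_i)]\ge(1-m)\big((1-\delta)^i-(1-2\delta)^i\big)f(\OPT)$. Finally, $(1-\delta)^n=1/2$ and $(1-2\delta)^n\le(1-\delta)^{2n}=1/4$.
\end{proof}

\subsection{Local search with decaying levels}

From now on in this section, $\F$ is down-closed. Define
\[
M:=2\alpha+2,\qquad\kappa:=\alpha-\tfrac12,\qquad
\bar u:=\begin{cases}1&\text{if }\alpha<2,\\1/2&\text{if }\alpha\ge2.\end{cases}
\]
With $\tau:=\min\{\eps/6,M^{-2}\}$, the remaining parameters are
\[
\eta:=\tau^2,\qquad R:=\lceil\tau^{-4}\rceil,\qquad
\delta:=\frac{\tau^2}{\alpha^2n},\qquad\ell:=\Big\lceil\frac1{\delta\tau^2}\Big\rceil\enspace.
\]
A \emph{state} is a pair $(S,y)$, where $S\in\F$ and $y\in[0,1]^E$ vanishes outside $S$. Its level sets are $X_t:=\{e\mid y(e)\ge t\}\subseteq S$ for $t\in(0,1]$, and its potential is
\[
\Phi(S,y):=f(S)+M\fL(y)\enspace.
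\]
The \emph{load} of an element $e$ is $\omega(e):=\chi^S(e)+My(e)$.

\medskip\noindent\textbf{Algorithm 1.} Set a counter $c(e)=0$ for each $e\in E$, and run $R$ phases. At the start of a phase, set $u(e)=\min\{c(e)_+,\bar u\}$ for all $e$, and set $(S,y)=(\emptyset,0)$. Then repeat the following step $\ell$ times.
\begin{enumerate}
\item For each distinct level set $X_t$, record $X_t$ and $\mathsf{DG}(X_t,S)$.
\item Add $\frac\eta\ell(\omega(e)-1)$ to each counter $c(e)$.
\item Let $z(e)=y(e)$ for $e\in S$ and $z(e)=1-u(e)$ for $e\notin S$. Solve $\mathsf{LP}(g,S)$ for the function $g(A):=f(A)+M\fL(z\circ\chi^A)$, and let $\lambda$ be an optimal solution.
\item Perform at most one of the following actions.
\begin{itemize}
\item \emph{Pivot:} with probability $\delta\lambda_A$, replace $(S,y)$ by $(A,z\circ\chi^A)$.
\item \emph{Decay:} with probability $1/2$, replace each $y(e)$ by $\big(y(e)-2\kappa\delta(1-y(e))\big)_+$.
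\end{itemize}
\end{enumerate}
Return the best recorded set $D$.

\medskip
The algorithm is well defined. The pivot probabilities sum to at most $\delta\alpha n\le1/2$. The function $g$ is non-negative and submodular because
\[
g(A)=f(A)+M\int_0^1f(A\cap\{e\mid z(e)\ge t\})\,dt\enspace.
\]
All recorded sets are feasible, since they are subsets of $S$. A state has at most $n+1$ level sets, so the algorithm is efficient. Throughout a phase we have $0\le y(e)\le(1-u(e))\chi^S(e)$.

The analysis rests on two lemmas. Fix $T=\OPT$. For the state at the start of a step, define
\begin{align*}
H_t&:=X_t\cup(S\cap T)\cup\{e\in T\setminus S\mid1-u(e)\ge t\}\enspace,\\
\Psi&:=f(S\cup T)+\alpha f(S\cap T)+M\int_0^1\big(f(H_t)+\alpha f(X_t\cap T)\big)\,dt\enspace.
\end{align*}
Let $V$ be the expected value of the best set recorded in this step, conditioned on the history before the step.

\begin{lem}\label{lem:drift}
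Conditioned on the history before a step, the expected increase of $\Phi$ in that step is at least $\delta\big(\Psi-M(\alpha+\frac32)V\big)$.
\end{lem}

Let $\E^*$ denote expectation over the run of the algorithm and over the state at the start of a step chosen uniformly from all $R\ell$ steps.

\begin{lem}\label{lem:avg}
Every $e\in E$ satisfies
\[
\E^*[\omega(e)]\le1+3M\tau\qquad\text{and}\qquad
\E^*\big[Mu(e)(1-\chi^S(e))-\alpha\omega(e)\big]\le2M\tau\enspace.
\]
\end{lem}

We first deduce the theorem from these lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We always have $0\le\Phi\le(1+M)f(T)$, and $\E^*[V]\le\E[f(D)]$. Summing Lemma~\ref{lem:drift} over each phase and using $(1+M)/(\delta\ell)\le M\tau$ gives
\begin{equation}\label{eq:upper}
\E^*[\Psi]\le M(\alpha+\tfrac32)\,\E[f(D)]+M\tau f(T)\enspace.
\end{equation}
The quantity $\Psi$ is a non-negative combination of values of $f$, with total weight $(1+\alpha)(1+M)$. The weight of the sets that contain a given element $e$ is
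\[
\begin{cases}
\omega(e)&\text{if }e\notin T,\\
1+M-Mu(e)(1-\chi^S(e))+\alpha\omega(e)&\text{if }e\in T.
\end{cases}
\]
By Lemma~\ref{lem:avg}, we can apply Lemma~\ref{lem:sep} to $\E^*[\Psi]$ with $a=1+M-2M\tau$ and $b=1+3M\tau$. This yields $\E^*[\Psi]\ge M(1-5\tau)f(T)$. Together with~\eqref{eq:upper}, we obtain $(\alpha+\frac32)\E[f(D)]\ge(1-6\tau)f(T)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Put $\gamma=2\kappa\delta$. A decay replaces $y$ by $y'=((1+\gamma)y-\gamma)_+$, whose level set at $t>0$ is $X_{(t+\gamma)/(1+\gamma)}$. Since $f(X_t)\le V$ for all $t$,
\[
\fL(y')=(1+\gamma)\int_{\gamma/(1+\gamma)}^1f(X_t)\,dt\ge(1+\gamma)\fL(y)-\gamma V\enspace.
\]
So the decay contributes at least $\delta M\kappa(\fL(y)-V)$ to the expected increase.

The current potential is $g(S)$, and a pivot to $A$ changes it to $g(A)$. Thus~\eqref{eq:cone} bounds the contribution of the pivots. Using $\alpha+1=M/2$ and $\alpha+1-\kappa=3/2$, the expected increase divided by $\delta$ is at least
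\begin{equation}\label{eq:drift}
g(S\cup T)+\alpha g(S\cap T)-M\int_0^1\Big(\tfrac12f(S)+\tfrac32f(X_t)\Big)dt-M\kappa V\enspace.
\end{equation}
Let $B_t=X_t\cup(S\cap T)$, which lies between $X_t$ and $S$. Lemma~\ref{lem:dg} gives
\[
\tfrac12f(S)+\tfrac32f(X_t)\le2V-f(B_t)+f(X_t)\enspace.
\]
Next, let $U_t=\{e\in S\cup T\mid z(e)\ge t\}$. Then $U_t\cap B_t=X_t$ and $U_t\cup B_t=H_t$, so submodularity gives
\[
f(U_t)+f(B_t)-f(X_t)\ge f(H_t)\enspace.
\]
Moreover,
\[
g(S\cup T)=f(S\cup T)+M\!\int_0^1\!f(U_t)\,dt,\qquad
g(S\cap T)=f(S\cap T)+M\!\int_0^1\!f(X_t\cap T)\,dt\enspace.
\]
Substituting into~\eqref{eq:drift} gives the lower bound $\Psi-M(2+\kappa)V$, and $2+\kappa=\alpha+\frac32$.
\end{proof}

Lemma~\ref{lem:avg} does not involve $f$. It uses only the bounds on the probabilities of entering and leaving. Fix an element $e$, omit it from the notation, and write $s=\chi^S(e)$. We begin with a single phase.

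\begin{lem}\label{lem:phase}
Condition on the history before a phase. Let $\bar s$, $\bar y$, and $\bar\omega=\bar s+M\bar y$ be the expected averages of $s$, $y$, and $\omega$ over the starts of its $\ell$ steps. Put $\xi=3\tau^2$.
\begin{enumerate}
\item[(i)] If $u=\bar u$, then $\bar\omega\le1+4\xi$.
\item[(ii)] $Mu(1-\bar s)-\alpha\bar\omega\le Mu(1-\bar\omega)+M^2\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $q=1-u$, and note that $1/(\delta\ell)+2\kappa^2\delta\le\xi$. In one step, the decay contributes at most $-2\kappa\delta y(1-y)+2\kappa^2\delta^2$ to the expected change of $y^2$.

Consider $J=y^2-q^2s\in[-1,0]$. When $e$ enters, $J$ stays at $0$. When $e$ leaves, which has probability at most $\alpha\delta$, it increases by $-J$. Since $2\kappa\ge\alpha$, the expected change of $J$ divided by $\delta$ is at most
\[
-\alpha J-\alpha y(1-y)+2\kappa^2\delta=\alpha(q^2s-y)+2\kappa^2\delta\enspace.
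\]
Now $J$ starts at $0$ and ends at $-1$ or above. Summing over the phase gives
\begin{equation}\label{eq:leave}
\bar y\le q^2\bar s+\xi\enspace.
\end{equation}
Next consider $y^2$. It increases only when $e$ enters, and $1-y\ge u$. So its expected change divided by $\delta$ is at most $q^2(1-s)-2\kappa uy+2\kappa^2\delta$. As $y^2$ starts at $0$ and is non-negative,
\begin{equation}\label{eq:enter}
2\kappa u\bar y\le q^2(1-\bar s)+\xi\enspace.
\end{equation}

(i) If $\alpha<2$, then $u=1$, so $y=0$ throughout and $\bar\omega\le1$. If $\alpha\ge2$, then $u=q=1/2$ and $M\le4\kappa$. Hence~\eqref{eq:enter} gives $M\bar y\le1-\bar s+4\xi$.

(ii) We have
\[
Mu(1-\bar s)-\alpha\bar\omega-Mu(1-\bar\omega)=M(Mu-\alpha)\bar y-\alpha\bar s\enspace.
\]
This is non-positive if $Mu\le\alpha$. Otherwise, by~\eqref{eq:leave}, it suffices to show that
\[
\varphi(u):=M(Mu-\alpha)(1-u)^2\le\alpha\qquad\forall u\in[0,\bar u]\enspace.
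\]
The function $\varphi$ increases up to $u^*=(M+2\alpha)/(3M)\ge1/2$ and decreases on $[u^*,1]$. For $\alpha\ge2$, its maximum on $[0,\bar u]$ is $\varphi(1/2)=(\alpha+1)/2\le\alpha$. For $1\le\alpha<2$, the maximum is $\varphi(u^*)=\frac{2(\alpha+2)^3}{27(\alpha+1)}$. This is at most $\alpha$ because
\[
27\alpha(\alpha+1)-2(\alpha+2)^3=(\alpha-1)(16+13\alpha-2\alpha^2)\ge0\enspace.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:avg}]
Let $c_r$ and $u_r$ be the values at the start of phase $r$, and let $\omega_r$ be the realized average load in that phase. Then
\[
c_1=0,\qquad c_{r+1}=c_r+\eta(\omega_r-1),\qquad|\omega_r-1|\le M\enspace.
\]
The conditional expectation of $\omega_r$ is the number $\bar\omega$ of Lemma~\ref{lem:phase}.

For the first claim, we use
\[
(c_{r+1})_+^2\le(c_r)_+^2+2\eta(c_r)_+(\omega_r-1)+\eta^2M^2\enspace.
\]
If $c_r\le\bar u$, then $(c_r)_+(\omega_r-1)\le M$. Otherwise $u_r=\bar u$, and Lemma~\ref{lem:phase}(i) bounds the conditional expectation of this product by $4\xi c_r\le4\xi\eta MR$. Summing over the phases,
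\[
\frac{\E[(c_{R+1})_+^2]}{(\eta R)^2}\le\frac{2M}{\eta R}+8M\xi+\frac{M^2}R\le(26M+M^2)\tau^2\le9M^2\tau^2\enspace.
\]
Therefore $\E^*[\omega]-1=\E[c_{R+1}]/(\eta R)\le3M\tau$.

For the second claim, let $\Gamma(c)=\int_0^c\min\{x_+,\bar u\}\,dx$. This function is non-negative, its derivative is $1$-Lipschitz, and $\Gamma'(c_r)=u_r$. Hence
\[
0\le\Gamma(c_{R+1})\le\eta\sum_{r=1}^Ru_r(\omega_r-1)+\tfrac12R\eta^2M^2\enspace,
\]
which gives $\E^*[u(1-\omega)]\le\eta M^2/2$. By Lemma~\ref{lem:phase}(ii) and $\tau\le M^{-2}$,
\[
\E^*[Mu(1-s)-\alpha\omega]\le\tfrac12\eta M^3+M^2\xi\le\tfrac12M\tau+3\tau\le2M\tau\enspace.\qedhere
\]
\end{proof}

\subsection{Applications}

Let $\F$ be the intersection of $k\ge2$ matroids or a $k$-exchange system. Let $N(S)$ consist of the feasible sets obtained from $S$ by adding at most $p$ elements and deleting at most $(k-1)p+1$. This neighborhood function is $(k-1+1/p)$-conic by~\cite[Theorem~13]{BZ}, which builds on~\cite{LSV,FNSW}. Each neighborhood can be listed with $n^{O(kp)}$ feasibility tests. Theorem~\ref{thm:main} with a large constant $p$ now gives Corollary~\ref{cor:k}.

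Matchings and $b$-matchings in general graphs are $2$-exchange systems~\cite{FNSW}. For these constraints and for two matroids, the factor rises from $1/4$ to $2/5$, up to $\eps$. For $k=3$, it rises from $2/9$ to $2/7$. For the intersection of a large number of matroids, the result of~\cite{FW} remains stronger.

\section{Hardness of approximation}\label{sec:hard}

To prove Theorem~\ref{thm:hard}, we start from a known family $\F_0$ of low value and add a random set $T$ of high value. We arrange that, with high probability, $d_\alpha(S,T)$ already lies in the cone of $P_{\F_0}$ at any given vertex $S$. The neighborhood of $S$ then need not change. Hiding a random transversal behind a bound on the number of colors follows the lower bound for linear optimization oracles in~\cite{BZ}. In part~(ii), we use the hidden cut function of Feige, Mirrokni, and Vondr\'ak~\cite{FMV}, and combine it with a second term in the spirit of Oveis Gharan and Vondr\'ak~\cite{OV}.

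Throughout, $L:=1/(\alpha+1)$. We prove the theorem with $O(\eps)$ in place of $\eps$, where the implied constant depends only on $\alpha$.

\subsection{A family of bad instances}

A \emph{gadget} consists of
\begin{itemize}
\item a finite set $G$ and a down-closed family $\G\subseteq2^G$;
\item a non-decreasing cost function $\psi\colon2^G\to\mathbb R_{\ge0}$ with $\psi(\emptyset)=0$;
\item a random set $t\in\G$ containing each element with probability at most $1/2$.
\end{itemize}
An \emph{exchange} from $s\in\G$ toward $t$ is a choice of $\lambda_a\ge0$ for $a\in\G\setminus\{s\}$ with $\sum_a\lambda_a(\chi^a-\chi^s)=d_\alpha(s,t)$. This equation forces $\sum_a\lambda_a\le\alpha|G|$. The \emph{price} of the exchange is $\sum_a\lambda_a(\psi(a)-\psi(s))$. The gadget has \emph{budget} $\rho$ if, for every $s\in\G$, one can choose an exchange toward each outcome of $t$ such that
\[
\E_t[\text{price}]\le(\alpha+1)(\rho-\psi(s))\enspace.
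\]

In our gadgets, $G$ contains $k$ disjoint \emph{colors} of $q$ elements each. A \emph{transversal} consists of one element of each color. We write $h(s)$ for the fraction of colors that $s$ meets.

\begin{lem}\label{lem:gadget}
For every $\eps>0$, the following gadgets exist.
\begin{enumerate}
\item[(i)] The set $G$ is the union of the colors, $t$ is a uniformly random transversal, $\psi=h$, and the budget is $L+\eps$.
\item[(ii)] The set $G$ has one further element $b$. The set $t$ is $\{b\}$ with probability $1/2$, and otherwise a uniformly random transversal. The cost satisfies $\psi(s)\ge h(s)$ if $b\notin s$, and $\psi(s)\ge L$ if $b\in s$. The budget is $L(1+L)/2+2\eps$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\G$ consist of the sets of size at most $r$. We choose $k$, then $r$, then $q$ sufficiently large. In case~(ii), let $Q(h)=(h-L)_+^2/(4\eps)$ and, with $h=h(s)$,
\[
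\psi(s)=\begin{cases}h+Q(h)&\text{if }b\notin s,\\L+\eps+2Q(h)&\text{if }b\in s.\end{cases}
\]
This function is non-decreasing because $h\le L+\eps+Q(h)$. In both cases, $\max\psi$ does not depend on $k$, $r$, or $q$.

We use the following exchange. Add each element of $t\setminus s$ separately, with coefficient $1$. Partition $s\setminus t$ into blocks and delete each block separately, with coefficient $\alpha$. If $b\in s\setminus t$, all of $s\setminus t$ is one block. Otherwise the blocks are the color classes of $s\setminus t$.

When computing the expected price, we may make two simplifications at an arbitrarily small error.
\begin{itemize}
\item \emph{We ignore the size bound.} If $|s|=r$, combine each addition with the deletion of one element of $s\setminus t$, splitting the coefficient evenly among these elements. By monotonicity, this does not raise the price. It deletes each element of $s\setminus t$ with total coefficient $\nu\le k/(r-k)$, so we lower the block coefficients to $\alpha-\nu$. The price grows by at most $\nu k\max\psi$.
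\item \emph{We assume that $t$ contains no colored element of $s$.} This fails with probability at most $r/q$, and the price is at most $(1+\alpha)k\max\psi$ in absolute value.
\end{itemize}
Under this assumption, the elements of a transversal offer $(1-h)k$ additions that raise $h$ by $1/k$. Deleting color classes offers $hk$ deletions that lower $h$ by $1/k$.

In case~(i), the price is $(1-h)-\alpha h=(\alpha+1)(L-\psi(s))$, as required.

In case~(ii), we replace differences of $Q$ by derivatives, at an error of $O(1/(\eps k))$. Note that $Q'\ge0$ and $(h-L)Q'(h)=2Q(h)$. If $b\notin s$, the expected price is
\[
\Big(\frac{1-h}2-\alpha h\Big)(1+Q')+\frac12(L+\eps-h+Q)\enspace.
\]
Since $\frac{1-h}2-\alpha h\le-(\alpha+\frac12)(h-L)$, this is at most
\[
\frac{1+L+\eps}2-(\alpha+1)h-\Big(2\alpha+\frac12\Big)Q\le\frac{1+L+\eps}2-(\alpha+1)\psi(s)\enspace.
\]
If $b\in s$, then a transversal leads to the additions and to the deletion of all of $s$, while $t=\{b\}$ leads to the deletion of color classes. The expected price is
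\[
\frac{1-h-\alpha h}2\cdot2Q'-\frac\alpha2\psi(s)\le-2(\alpha+1)Q-\frac{\alpha L}2
=\frac{1+L}2+(\alpha+1)\big(\eps-\psi(s)\big)\enspace.
\]
Both bounds are at most $(\alpha+1)\big(L(1+L)/2+\eps-\psi(s)\big)$. One more $\eps$ in the budget absorbs the errors.
\end{proof}

Fix one of these gadgets. Round $\psi$ up to multiples of $1/Z$ for a large integer $Z$. This raises the budget by at most $\eps$; let $\rho$ be the new budget. Let $E$ be the disjoint union of $p$ copies of $G$, where $p\to\infty$, and write $S_j$ for the part of $S\subseteq E$ in copy $j$. Define
\[
\F_0:=\Big\{S\subseteq E\ \Big|\ S_j\in\G\text{ for all }j,\ \ \psi(S):=\sum_j\psi(S_j)\le(\rho+\eps)p\Big\}\enspace.
\]
Let $T$ consist of an independent sample of $t$ in each copy, and let $\F:=\F_0\cup2^T$. Both families are down-closed.

Put $\theta=1/((\alpha+1)|G|)$. Call $S\in\F_0$ \emph{good} if $\chi^S+\theta d_\alpha(S,T)\in P_{\F_0}$. We define
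\[
N(S):=\begin{cases}N_{\F_0}(S)&\text{if $S$ is good},\\N_\F(S)&\text{otherwise.}\end{cases}
\]

\begin{lem}\label{lem:valid}
The function $N$ is $\alpha$-conic for $\F$. If $\alpha=1$, then $N=N_\F$.
\end{lem}
\begin{proof}
The polyhedral neighborhood function of a down-closed family is $\alpha$-conic, since
\[
d_\alpha(S,T')=(\chi^{T'}-\chi^S)+(\alpha-1)(\chi^{S\cap T'}-\chi^S)\enspace.
\]
It remains to consider a good set $S$ and a target $T'\subseteq T$. Here
\[
0\le\chi^S+\theta d_\alpha(S,T')\le\chi^S+\theta d_\alpha(S,T)\in P_{\F_0}\enspace.
\]
As $P_{\F_0}$ is down-closed, $d_\alpha(S,T')$ lies in the cone of $P_{\F_0}$ at $\chi^S$. For $\alpha=1$, this shows that $P_\F$ and $P_{\F_0}$ have the same cone at $\chi^S$. A ray from $\chi^S$ contains at most one other $0/1$-point, so the neighbors are the same as well.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

The key fact is that any single query is unlikely to reveal $T$.

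\begin{lem}\label{lem:query}
For every fixed $S\subseteq E$, the neighborhood oracles of $(\F,N)$ and $(\F_0,N_{\F_0})$ give the same answer with probability $1-e^{-\Omega(p)}$. Moreover, all neighborhoods $N_{\F_0}(S)$ have polynomial size.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
In case~(i), use gadget~(i) and let $f(S)=f_0(S)=\frac1p\sum_jh(S_j)$. This is a coverage function with $f(T)=1$ and $f_0\le L+O(\eps)$ on $\F_0$.

In case~(ii), use gadget~(ii), and write $b_j$ for the element $b$ of copy $j$. Let $\sigma_j=1$ if $T_j=\{b_j\}$, and $\sigma_j=-1$ otherwise. For $S\subseteq E$, put
\[
Y=\{j\mid b_j\in S\},\qquad y=\frac{|Y|}p,\qquad w=\frac1p\sum_{j\in Y}\sigma_j\enspace.
\]
With $\beta=\sqrt{1-L^2}/L-1>0$, define
\[
f_0(S)=2y(1-y)+\frac{2\beta}p\sum_{j\notin Y}h(S_j),\qquad
f(S)=f_0(S)+2(|w|-\eps)_+^2\enspace.
\]
Both functions are non-negative and submodular. Indeed, each term $\mathbf 1[b_j\notin S]\,h(S_j)$ is submodular. With respect to two distinct elements $b_i,b_j$, the second difference of $2y(1-y)$ is $-4/p^2$, and that of $2(|w|-\eps)_+^2$ is at most $4/p^2$.

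By Hoeffding's inequality, $f(S)=f_0(S)$ with probability $1-e^{-\Omega(p)}$ for each fixed $S$. With the same probability, the set $T$ has $y=w=\frac12\pm\eps$, and so $f(T)\ge1+\beta-O(\eps)$. On the other hand, every $S\in\F_0$ satisfies
\[
\frac1p\sum_{j\notin Y}h(S_j)+Ly\le\frac{L(1+L)}2+O(\eps)\enspace.
\]
Up to $O(\eps)$, its value $f_0(S)$ is therefore at most
\[
\max_y\big\{2y(1-y)+\beta L(1+L-2y)\big\}\le\frac{1-L^2+(1+\beta)^2L^2}2=1-L^2\enspace.
\]
The ratio of the two values is $(1-L^2)/(1+\beta)=L\sqrt{1-L^2}=\sqrt{\alpha(\alpha+2)}/(\alpha+1)^2$.

In either case, fix the random bits of the algorithm and run it on $(\F_0,N_{\F_0},f_0)$. This instance does not depend on $T$, so the queried sets and the output are fixed. Recall that $n=|G|p$ with $|G|$ constant, and choose $c$ small enough. By Lemma~\ref{lem:query} and a union bound, with probability at least $1-2^{-cn}$ the bound on $f(T)$ holds and both oracles of $(\F,N,f)$ give the same answers on all these sets. The algorithm then behaves identically on the two instances. It sees only neighborhoods of $\F_0$ and returns a set of value at most $\max_{\F_0}f_0\le(\rho^*+O(\eps))f(T)$.
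\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:query}]
First let $S\notin\F_0$. The answers differ only if $S\subseteq T$. In that case all parts $S_j$ belong to $\G$, so $\psi(S)>(\rho+\eps)p$, and $\Omega(p)$ of the parts are non-empty. Each non-empty part lies in $T_j$ independently with probability at most $1/2$.

Now let $S\in\F_0$. We show that $S$ is good with probability $1-e^{-\Omega(p)}$. In copy $j$, take the exchange $\lambda$ from $S_j$ toward $T_j$. Let $\mu_j$ be the distribution on $\G$ with mass $\theta\lambda_a$ on each $a\ne S_j$ and the remaining mass on $S_j$. The means of these distributions form the vector $\chi^S+\theta d_\alpha(S,T)$. Let $K=\sum_j\E_{a\sim\mu_j}[\psi(a)]$. The budget condition gives
\[
\E_T[K]\le\psi(S)+\frac{\rho p-\psi(S)}{|G|}\le(\rho+\eps)p-\frac{\eps p}{|G|}\enspace.
\]
The $p$ summands of $K$ are independent and bounded. Hence $K\le(\rho+\eps)p-\max\psi$ with probability $1-e^{-\Omega(p)}$.

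Assume that this holds. The tuple $(\mu_j)_j$ lies in a product of simplices, on the hyperplane where the total expected cost equals $K$. Every vertex of this section lies on an edge of the product. The two ends of such an edge are sets that differ in only one copy, so both have cost at most $K+\max\psi$ and belong to $\F_0$. It follows that $\chi^S+\theta d_\alpha(S,T)\in P_{\F_0}$.

It remains to bound the neighborhoods. Let $C=Z\max\psi$. We show that adjacent sets $S,A\in\F_0$ differ in at most $2C+1$ copies. Suppose that they differ in a set $I$ of more copies, and assume $\psi(A)\ge\psi(S)$. The numbers $\Delta_j=Z(\psi(A_j)-\psi(S_j))$ for $j\in I$ are integers in $[-C,C]$ with sum $\Delta\ge0$.

We claim that some non-empty proper subset $I'\subset I$ has a sum in $[0,\Delta]$. List the numbers one at a time. Take a non-negative number when the partial sum is at most $0$; one is available because $\Delta\ge0$. Take a negative number when the partial sum is positive. If no negative number is left at such a moment, the current prefix serves as $I'$. Otherwise all partial sums lie in $[-C,C]$. Two of the first $|I|$ partial sums then coincide, and the numbers between them serve as $I'$.

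Exchanging the parts of $S$ and $A$ in the copies $I'$ gives two new sets of cost at most $\psi(A)$. They belong to $\F_0$, and their characteristic vectors sum to $\chi^S+\chi^A$. So $S$ and $A$ are not adjacent, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}(ii)}

We use the symmetry gap theorem of Vondr\'ak~\cite[Theorem~1.8]{V}, which states the following. Let a permutation group act on the ground set, and let $\bar x$ be the average of $x$ over the group. Suppose that $f$ is invariant, and that membership of $S$ in $\F$ depends only on $\overline{\chi^S}$. Let $F$ be the multilinear extension of $f$, and let
\[
\gamma=\max_{x\in P_\F}F(\bar x)\Big/\max_{x\in P_\F}F(x)\enspace.
\]
A \emph{refinement} of $\F$ replaces each element by $p$ copies, and declares a set feasible if the vector of fractions of copies that it contains lies in $P_\F$. Then a $(1+\eps)\gamma$-approximation for non-negative submodular maximization over refinements of $\F$ requires exponentially many value queries.

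Our instance adapts those of~\cite{V,MF} so that its polytope has short edges. Let $k$ be large, $h=\lfloor mk\rfloor$, and $w=k-1-h\ge1$. The ground set consists of $B=\{b_1,\dots,b_k\}$ and $A=A_1\,\dot\cup\cdots\dot\cup\,A_k$, where $|A_i|=w$. Set
\[
\F=\{S\mid|S\cap B|-|S\cap A|=h\},\qquad
f(S)=\sum_{i:\,b_i\notin S}\frac{|S\cap A_i|}w\enspace.
\]
The function $f$ is a weighted directed cut function. The group permutes the indices $i$ and the elements inside each $A_i$. After complementing the coordinates in $A$, the family $\F$ consists of all sets of one fixed cardinality. Hence $P_\F=\{x\in[0,1]^{A\cup B}\mid x(B)-x(A)=h\}$.

The set $A_1\cup(B\setminus\{b_1\})$ is feasible and has value $1$. For $x\in P_\F$ with $x(A)=a$,
\[
F(\bar x)=\frac aw\Big(1-\frac{h+a}k\Big)\le\frac{(k-h)^2}{4k(k-1-h)}\enspace,
\]
and the right-hand side tends to $(1-m)/4$ as $k\to\infty$.

A refinement has the form $\{S\mid|S\cap B'|-|S\cap A'|=hp\}$ with $|B'|=kp$. It is explicit, and its neighbors differ in two elements. A uniformly random subset of $B'$ of size $hp$ is a start $S_0$ with marginals at most $m$. The claim follows.\qed

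\section{Conclusion}

For algorithms that see the constraint through polyhedral neighborhoods, two of the three cases are now settled. The optimal factor is $1/2$ for monotone functions and $(1-m)/4$ for general functions over general families. For general functions over down-closed families, we proved only that it lies in $[2/5,\sqrt3/4]$. Determining it is the main open problem.

The instances of Theorem~\ref{thm:hard} contain some very large neighborhoods, which the algorithm is unlikely to encounter. We do not know whether $1/2$ can be beaten for monotone functions when \emph{every} vertex of $P_\F$ has polynomial degree. Nor does the theorem give a lower bound for specific constraints such as matchings.

\end{document}
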